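# Steklov eigenvalue multiplicities and the total curvature of planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the multiplicities of Steklov eigenvalues on bounded planar domains. The known upper bounds either grow with the index of the eigenvalue or depend on the domain in an unspecified way. We prove that every multiplicity is at most an absolute constant times the total absolute curvature of the boundary. This bound does not involve the index, the smoothness of the boundary or the thickness of the domain. In particular, a single constant bounds all Steklov multiplicities of all convex planar domains. In addition, we construct discs with $N$ convex holes that have an eigenvalue of multiplicity at least $N$, which shows that the linear dependence on the total curvature is optimal.

## 1. Introduction

In the Steklov problem on a bounded planar domain $\Omega$, one looks for numbers $\sigma$ and nonzero functions $u$ such that

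$$
\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega, \tag{1.1}
$$

where $\nu$ is the outward normal. The eigenvalues form a sequence $0=\sigma_0<\sigma_1\le\sigma_2\le\dots$, and we write $m_k(\Omega)$ for the multiplicity of $\sigma_k$. We refer to [9] for an overview of the subject.

In this paper, we ask which geometric quantity controls all the numbers $m_k(\Omega)$ at once. Whether Steklov multiplicities admit uniform bounds was asked in [11]; see also [9, Section 6.3].

The established approach counts nodal domains. It gives $m_k\le 2k$ for simply connected domains [1], and $m_k\le\min\{2k+1,\,k+2b\}$ for domains with $b$ boundary components [11]. Related bounds on surfaces are found in [7, 10]. All of these grow with $k$. For the Laplacian on planar domains such growth is unavoidable [4], and on surfaces of growing genus even the first Steklov multiplicity is unbounded [2].

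A second approach uses eigenvalue asymptotics. For a fixed smooth domain, the multiplicities are bounded [11], and $m_k\le 2b$ for large $k$ [8]. Precise asymptotics are also available for curvilinear polygons [12]. However, the index from which these results apply depends on the domain. To our knowledge, no bound independent of both $k$ and $\Omega$ was known even for convex domains.

Our main result is that

$$
m_k(\Omega)\le C\,\kappa(\Omega)\qquad\text{for all }k,
$$

where $\kappa(\Omega)$ is the total absolute curvature of $\partial\Omega$ and $C$ is an absolute constant. We also show that the order of this bound is optimal. Thus the largest multiplicity among planar domains with total curvature at most $\kappa$ is comparable to $\kappa$.

The proof selects $O(\kappa(\Omega))$ linear functionals and shows that an eigenfunction annihilated by all of them is zero. Two mechanisms make this possible. Along a thick, almost straight part of the boundary, an eigenfunction is a surface wave whose amplitude is almost constant, regardless of the number of wavelengths. In a long conformal cylinder, it is controlled by an exponential weight whose rate stays in a gap of the transversal spectrum.

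Several ingredients have a history. The complex form of the boundary condition goes back to Lewy [13], and the description by surface waves underlies [12]. Blow-up arguments with weights that avoid the transversal spectrum are standard in geometric analysis, see e.g. [15, 17]. Our examples use the stability principle of Colin de Verdière [5].

The paper is arranged as follows. Section 2 fixes the assumptions and notation, and Section 3 decomposes the domain and defines the weight. The upper bound is proved in Section 4, and its optimality in Section 5. Section 6 lists some remaining questions.

## 2. Setting

We identify $\mathbb R^2$ with $\mathbb C$ and write $z=x+iy$. The disc $\{|z|<r\}$ is denoted by $B_r$ and its upper half by $B_r^+$. The letter $C$ stands for absolute constants which may change between occurrences, and subscripts indicate any further dependence.

**Assumption 2.1.** The domain $\Omega\subset\mathbb C$ is bounded, connected and Lipschitz. On each of its $b$ boundary curves, the tangent angle $\theta$ has bounded variation, with jumps taken in $(-\pi,\pi)$.

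The *curvature* of a boundary arc is its measure with respect to $|d\theta|$, and $\kappa(\Omega)=\int_{\partial\Omega}|d\theta|$. Note that $\kappa(\Omega)\ge 2\pi b$. The assumption covers $C^2$ domains, polygons and all bounded convex domains. The latter have $\kappa(\Omega)=2\pi$.

We understand (1.1) in the weak sense and take the eigenfunctions to be real. They are continuous on $\overline\Omega$, see [14]. The eigenvalue $0$ is simple, and $\kappa$ is invariant under dilations. For the upper bound it is therefore enough to consider $\sigma=1$.

The domain $\Omega$ is conformally equivalent to one bounded by circles, and the equivalence extends to a homeomorphism of the closures. Hence $\Omega$ has a Schottky double, which is a closed Riemann surface of genus $b-1$ with an anticonformal involution $\iota$ fixing $\partial\Omega$.

A *boundary chart* is the restriction $\Phi\colon B_1^+\to\Omega$ of an injective conformal map from $B_1$ into the double that intertwines complex conjugation with $\iota$. We use the following classical facts [16, Chapters 3 and 6]. The map $\Phi$ is locally absolutely continuous on $(-1,1)$. The function $\arg\Phi'$ is bounded near compact subsets of $(-1,1)$, and its boundary values equal the tangent angle almost everywhere. (The multiply connected case reduces to the simply connected one by reflection.)

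In a boundary chart, an eigenfunction with $\sigma=1$ satisfies

$$
\Delta u=0\ \text{ in }B_1^+,\qquad -\partial_yu=Vu\ \text{ on }(-1,1), \tag{2.1}
$$

with $V=|\Phi'|$. To each boundary chart we associate

$$
\lambda=|\Phi'(i/2)|,\qquad s(x)=\int_0^xV(\xi)\,d\xi .
$$

Finally, we recall Koebe's estimate: if $\Phi$ is univalent in a disc of radius $r$ about $z$, then $|\Phi''(z)/\Phi'(z)|\le 4/r$.

## 3. Conformal decomposition

Fix $0<\varepsilon\le1/10$. We choose a finite set $X\subset\partial\Omega$, with at least three points on each boundary curve, such that every component of $\partial\Omega\setminus X$ has curvature at most $\varepsilon$. This can be done with $|X|\le C\kappa(\Omega)/\varepsilon$.

Let $S$ be the double with $X$ removed, equipped with its complete hyperbolic metric. Then $\iota$ is an isometry, and $S$ has area $2\pi(2b-4+|X|)\le C\kappa(\Omega)/\varepsilon$.

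We use the thick–thin decomposition [3, Chapter 4]. The standard cusp neighbourhoods and the standard collars of the short closed geodesics form a family of at most $C\kappa(\Omega)/\varepsilon$ disjoint cylinders, which is invariant under $\iota$. Each cylinder has conformal coordinates

$$
(t,\varphi)\in(0,L)\times\mathbb R/2\pi\mathbb Z,\qquad L\in(0,\infty].
$$

Put $\delta=\min\{t,L-t\}$ on the cylinders and $\delta=0$ elsewhere. The explicit form of the metric on collars and cusps gives an absolute constant $r_0\in(0,1]$ with the following property:

$$
\text{every hyperbolic ball of radius $r_0$ centred in }\{\delta\le2\}\text{ is embedded and lies in }\{\delta\le 3\}. \tag{3.1}
$$

A cylinder contained in $\Omega$ is called an *interior tube*. A cylinder that meets $\partial\Omega$ is invariant under $\iota$. Since every boundary curve contains points of $X$, the involution cannot fix a circle $t=\text{const}$. After a shift of $\varphi$ it therefore acts as $\varphi\mapsto-\varphi$, and the cylinder meets $\overline\Omega$ in the strip $(0,L)\times[0,\pi]$. We call this strip a *boundary tube*. Each of its two sides has curvature at most $\varepsilon$.

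### 3.1. Weights and cells

On a boundary tube, let $\Phi(t+i\varphi)$ be the coordinate map into $\Omega$, and define

$$
\log c(t)=\frac1\pi\int_0^\pi\log|\Phi'(t+i\varphi)|\,d\varphi .
$$

By Koebe's estimate, $c$ is finite and continuous. If $c$ takes the value $1$, we *mark* one value of $t$ at which it does.

Let $g\colon[0,\infty]\to[\frac12,\frac32]$ equal $\frac32$ on $[0,\frac23]$, equal $\frac12$ on $[1,\infty]$, and be affine in between. We set $\gamma(t)=g(c(t))$ on boundary tubes and $\gamma=\frac12$ on interior tubes. The weight is

$$
W=\max\Big\{\exp\Big(-\int_0^t\gamma\Big),\ \exp\Big(-\int_t^L\gamma\Big)\Big\} \tag{3.2}
$$

on the tubes, and $W=1$ on the rest of $\overline\Omega\setminus X$. Thus $0<W\le1$ and $|\partial_t\log W|\le\frac32$. Moreover, $W\ge e^{-9/2}$ on $\{\delta\le3\}$.

A *cell* is either a univalent map $B_1\to\Omega$, or a boundary chart that sends $(-1,1)$ into $\partial\Omega\setminus X$. Its *core* is the image of $\overline{B_{1/4}}$ or of $\overline{B^+_{1/4}}$, respectively.

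For an integer $T\ge2$, let $\mathcal E_T$ consist of the points of $\overline\Omega\setminus X$ at which $\delta\le T$, together with the points of boundary tubes whose $t$-coordinate is within $T$ of the marked value.

**Lemma 3.1.** *The set $\mathcal E_T$ is covered by the cores of at most $CT\kappa(\Omega)/\varepsilon$ cells, on each of which $\sup W\le C\inf W$.*

*Proof.* Let $p\in\overline\Omega\setminus X$ satisfy $\delta(p)\le2$. If $p$ is within hyperbolic distance $r_0/100$ of $\partial\Omega$, take the ball of radius $r_0/2$ about a nearest boundary point. By (3.1) this ball is embedded, and $\iota$ acts on it as the reflection in a diameter. Otherwise take the ball of radius $r_0/100$ about $p$.

Uniformizing the ball gives a cell in $\{\delta\le3\}$ whose core contains all points of $\overline\Omega$ within $r_0/1000$ of $p$. A maximal $r_0/1000$-separated set of such points $p$ has at most $C\operatorname{area}(S)$ elements.

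In each tube, the remainder of $\mathcal E_T$ consists of at most three pieces of length at most $2T$ in $\{\delta>2\}$. These are covered by the cores of $CT$ flat discs and half-discs of radius at most $1$. The bound on $W$ follows from the properties listed after (3.2). ∎

## 4. Multiplicity analysis

We first study eigenfunctions in a single chart or tube, and then combine the results.

### 4.1. Preliminaries

For a real measure $\mu$ on $\mathbb R$ with compact support and total variation $\|\mu\|$, let

$$
P_\mu(z)=-\int\log\frac{z-\xi}{|i-\xi|}\,d\mu(\xi),\qquad y\ge0 .
$$

For $x\in[-R,R]$, the modulus of the integrand is at most $C_R+\log^+(1/|x-\xi|)$. Jensen's inequality thus gives

$$
\int_{-R}^R\exp\big(|P_\mu(x)|/(2\|\mu\|)\big)\,dx\le C_R .
$$

Consequently, $e^{P_\mu}$ is bounded in $L^2_{\rm loc}(\mathbb R)$ for $\|\mu\|\le1/10$, and

$$
e^{P_\mu}\to1\ \text{ in }L^2_{\rm loc}(\mathbb R)\text{ and locally uniformly in }\{y>0\},\quad\text{as }\|\mu\|\to0. \tag{4.1}
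$$

**Lemma 4.1.** *Let $\Phi$ be a boundary chart whose boundary arc has curvature at most $\varepsilon\le 1/10$. After a rotation of $\Omega$,*

$$
\Phi'=e^{h+P_\mu},
$$

*where $\|\mu\|\le\varepsilon$, and $h$ is holomorphic in $B_1$, real on $(-1,1)$ and satisfies $|h'|\le C_r$ on $B_r$ for each $r<1$.*

*Proof.* Let $\pi\mu$ be the pull-back of $d\theta$ to $(-1,1)$, and set $h=\log\Phi'-P_\mu$. Then $\operatorname{Im}h$ is locally bounded up to $(-1,1)$ and has constant boundary values almost everywhere. A rotation makes this constant zero, and $h$ extends by reflection.

Koebe's estimate gives $|h'|\le C_r/|y|$ on $B_r$. On the circle $|z|=r$ we have $|z^2-r^2|=2r|y|$. The maximum principle applied to $(z^2-r^2)h'(z)$ now bounds $h'$ on smaller discs. ∎

In particular, $\|V\|_{L^2(-r,r)}\le C_r\lambda$, and

$$
|\arg\Phi'|\le\pi\varepsilon+Cy,\qquad |\Phi''/\Phi'|\le\varepsilon/y+C\qquad\text{in }B^+_{3/4}. \tag{4.2}
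$$

For a harmonic function $u$, we write $f'=u_x-iu_y$, which is holomorphic.

**Lemma 4.2.** *Consider solutions of (2.1) with $|u|\le1$ and with $V$ in a bounded subset of $L^2_{\rm loc}(-1,1)$. Then $f'$ is locally in the Hardy class $H^2$, with boundary values $u_x+iVu$. For each $r<1$, the functions $y^{1/2}|f'|$ are uniformly bounded on $B_r^+$.*

*Hence the solutions are equicontinuous on $\overline{B_r^+}$. If $V_n\to V$ in $L^2_{\rm loc}$, then a subsequence of the corresponding solutions converges locally uniformly, up to $(-1,1)$, to a solution with coefficient $V$.*

*Proof.* For $r<r'<1$, the function

$$
u(z)+\frac1\pi\int_{-r'}^{r'}\log|z-\xi|\,V(\xi)u(\xi)\,d\xi
$$

is bounded and has zero Neumann data on $(-r',r')$. It therefore extends harmonically to $B_{r'}$. The complex derivative of the integral is a Cauchy integral of a function bounded in $L^2$. This gives the estimates, and the last claim follows from the Arzelà–Ascoli theorem. ∎

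We also note that if $u$ is harmonic in $B_1^+$, continuous up to $(-1,1)$ and bounded by $1$, then the maximum principle gives

$$
|u(z)|\le\sup_{[-1/2,1/2]}|u|+Cy\qquad\text{in }B_{1/4}^+ . \tag{4.3}
$$

Lemma 4.2 is useful only when $\lambda$ is bounded. The next result covers the opposite regime, and requires no relation between $\lambda$ and $\varepsilon$.

**Lemma 4.3.** *Let $\Phi_n$ be boundary charts whose arcs have curvature at most $\varepsilon_n\to0$, and suppose that $\lambda_n\to\infty$. Let $u_n$ be uniformly bounded solutions of (2.1) with $V=|\Phi_n'|$. Then there are $\alpha_n\in\mathbb C$ such that*

$$
\sup_{|x|\le1/2}\big|u_n(x)-\operatorname{Re}\big(\alpha_ne^{is_n(x)}\big)\big|\to0 .
$$

*Moreover, $\sup_I|u_n|-|\alpha_n|\to0$ for every fixed interval $I\subset[-\frac12,\frac12]$ of positive length.*

*Proof.* We assume that $|u_n|\le1$, rotate as in Lemma 4.1, and omit the index $n$. By (4.2), there is an absolute constant $\eta\le\frac14$ such that, for large $n$,

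$$
|\arg\Phi'(\xi+iy)-\omega|\le\pi/3\qquad\text{for }|\xi|\le\tfrac12,\quad 0<y\le\eta,\quad|\omega|\le\pi\varepsilon .
$$

For such $\xi$ and $\omega$ we define

$$
E(z)=\exp\big(ie^{-i\omega}(\Phi(z)-\Phi(\xi))\big),\qquad
A(\xi,\omega)=u(\xi)+\int_\xi^{\xi+i\eta}E(z)f'(z)\,dz .
$$

Let $d(y)=\int_0^y|\Phi'(\xi+it)|\,dt$. Then $|E(\xi+iy)|\le e^{-d(y)/2}$. By (4.2),

$$
C^{-1}(t/y)^{1/2}\le d'(t)/d'(y)\le C(y/t)^{1/2}\qquad\text{for }0<t\le y\le\eta. \tag{4.4}
$$

Thus $d(y)\le Cy\,d'(y)$ and $d(\eta)\ge\lambda/C$. The interior estimate $|f'|\le C/y$ now yields

$$
|\partial_\omega A|\le C\int_0^\eta \frac{d(y)}{y}\,e^{-d(y)/2}\,dy\le C\int_0^\eta d'(y)\,e^{-d(y)/2}\,dy\le C. \tag{4.5}
$$

*Step 1: the amplitude is almost constant.* For fixed $\omega$, the function $\exp(ie^{-i\omega}\Phi)f'$ is locally in $H^2$, so its primitive is absolutely continuous on $[-\frac12,\frac12]$. Hence $A$ is absolutely continuous in $\xi$. On the real axis, $f'=u_x+iVu$ and $\Phi'=Ve^{i\theta}$. Differentiation therefore gives

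$$
\partial_\xi A=-iVu-iVe^{i(\theta-\omega)}(A-u)+R,\qquad R=(Ef')(\xi+i\eta),
$$

where $|R|\le Ce^{-\lambda/C}$. Equivalently,

$$
\partial_\xi\big(e^{is}A\big)=e^{is}\Big(iV(A-u)\big(1-e^{i(\theta-\omega)}\big)+R\Big). \tag{4.6}
$$

We now let $\omega=\omega(\xi)$ be a step function with $|\omega|\le\pi\varepsilon$ and total variation at most $\pi\varepsilon$. We use (4.6) on the steps and (4.5) at the jumps.

For fixed $n$, the function $A$ is bounded and $V$ is integrable. Hence the contribution of the first term in (4.6) tends to zero as these step functions converge uniformly to $\theta$. Using (4.5) again at the two endpoints, we obtain

$$
\big|e^{is(\xi)}A(\xi,0)-A(0,0)\big|\le C\varepsilon+Ce^{-\lambda/C},\qquad|\xi|\le\tfrac12. \tag{4.7}
$$

*Step 2: the amplitude determines $u$.* We claim that $u_n(\xi_n)-2\operatorname{Re}A_n(\xi_n,0)\to0$ for every sequence $\xi_n\in[-\frac12,\frac12]$. It suffices to prove this along a subsequence.

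By (4.4), there is $r\in(0,\eta)$ with $r\,d'(r)=1$, and $r\to0$ as $n\to\infty$. Set

$$
\tilde\Phi(z)=\Phi(\xi+rz)-\Phi(\xi),\qquad \tilde u(z)=u(\xi+rz).
$$

Then $|\tilde\Phi'(i)|=1$. Lemma 4.1 and (4.1) show that $\tilde\Phi'\to1$ in $L^2_{\rm loc}(\mathbb R)$ and locally uniformly in the upper half-plane. By Lemma 4.2, a subsequence of $\tilde u$ converges to a bounded harmonic function $U$ on the half-plane with $-U_y=U$ on $\mathbb R$.

The harmonic function $U_y+U$ vanishes on $\mathbb R$ and is bounded, by boundary regularity. It is therefore zero. It follows that $U=\operatorname{Re}(\alpha e^{iz})$ for some $\alpha\in\mathbb C$.

In the rescaled variable, the integrand defining $A(\xi,0)$ is bounded by $Cy^{-1/2}e^{-\sqrt y/C}$. This follows from Lemma 4.2 for $y\le1$, and from (4.4) and the interior estimate for $y\ge 1$. Dominated convergence gives

$$
A_n(\xi_n,0)\to\operatorname{Re}\alpha-\alpha\int_0^\infty e^{-2y}\,dy=\bar\alpha/2 .
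$$

Since $u_n(\xi_n)\to\operatorname{Re}\alpha$, the claim follows.

Together with (4.7), this proves the first assertion with $\alpha_n=2\overline{A_n(0,0)}$. The second assertion follows because $\int_IV_n\to\infty$, by Lemma 4.1 and (4.1). ∎

We next describe the geometry of long boundary tubes.

**Lemma 4.4.** *Consider a sequence of boundary tubes with $\varepsilon_n\to0$, where $t$ is shifted so that the $n$th tube contains $\{|t|\le n\}$. Along a subsequence, there is $\beta\in\mathbb R$ such that*

1. *$|\Phi_n'|/c_n(0)\to e^{\beta t}$ locally uniformly in the open strip, and in $L^2_{\rm loc}$ on both of its sides;*
2. *$(\log c_n)'\to\beta$ in the $L^\infty$-norm taken over the entire $n$th tube.*

*Proof.* We apply Lemma 4.1 on unit half-discs centred on the sides, and Koebe's estimate away from the sides. Along a subsequence, $\Phi_n''/\Phi_n'$ converges in the open strip to a bounded holomorphic function which extends across both sides and is real there. By repeated reflection and Liouville's theorem, the limit is a real constant $\beta$.

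By Lemma 4.1 and (4.1), the quotient $|\Phi_n'|/|\Phi_n'(i\pi/2)|$ converges to $e^{\beta t}$ in the sense of the first assertion. Koebe's estimate lets us pass to the limit in the integral defining $c_n$. Hence $c_n(t)/|\Phi_n'(i\pi/2)|\to e^{\beta t}$, which proves the first assertion.

By the Cauchy–Riemann equations,

$$
\pi(\log c_n)'(t)=\arg\Phi_n'(t+i\pi)-\arg\Phi_n'(t)\qquad\text{for almost every }t.
$$

The right-hand side varies by at most $2\varepsilon_n$ over the entire tube. Since $\log c_n(1)-\log c_n(0)\to\beta$, the second assertion follows. ∎

The last lemma explains the choice of $g$. For $c=\infty$, the condition $\partial_\nu U=cU$ is read as $U=0$.

**Lemma 4.5.** *Let $c\in[0,\infty]$, and let $U$ be harmonic on $\mathbb R\times(0,\pi)$, continuous up to the sides, and satisfy $\partial_\nu U=cU$ there. If $|U|\le2e^{\pm g(c)t}$ on the whole strip, for one choice of sign, then $U=0$.*

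*Proof.* Put $\gamma=g(c)$, and expand $U$ in the eigenfunctions of $-\partial_\varphi^2$ on $(0,\pi)$ with the given boundary condition. The coefficient belonging to an eigenvalue $e$ solves $a''=ea$. It is $O(e^{\pm\gamma t})$ on all of $\mathbb R$, so it vanishes unless $e=\gamma^2$.

For $c=\infty$, the eigenvalues are $1,4,9,\dots$, while $\gamma^2=\frac14$. For finite $c$, the number $\gamma^2$ is an eigenvalue only if

$$
c=-\gamma\tan(\gamma\pi/2)\qquad\text{or}\qquad c=\gamma\cot(\gamma\pi/2).
$$

For $\gamma=\frac32$ these values are $\pm\frac32$, which excludes $c\le\frac23$. For $\gamma=\frac12$ they are $\mp\frac12$, which excludes $c\ge1$.

It remains to consider $c\in[\frac23,1]$. If $\gamma\in[\frac12,1]$, then both values are at most $\frac12$, whenever they are defined. If $\gamma\in(1,\frac32]$, then the first exceeds $1$ and the second is negative. Thus $\gamma^2$ is never an eigenvalue. ∎

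### 4.2. The upper bound

We can now state and prove the main theorem.

**Theorem 4.6.** *There is an absolute constant $C$ such that every domain satisfying Assumption 2.1 has*

$$
m_k(\Omega)\le C\,\kappa(\Omega)\qquad\text{for all }k\ge0 .
$$

*Proof.* For an integer $n\ge10$, we use the decomposition of Section 3 with $\varepsilon=1/n$ and $T=n$. In each cell from Lemma 3.1, we impose the following linear conditions on an eigenfunction with eigenvalue $1$:

- (a) in the coordinate of the cell, it vanishes to order $n$ at $i/2$;
- (b) if the cell is a boundary chart with $s(\frac12)\ge\frac\pi2$, it vanishes at $0$ and at the point where $s=\frac\pi2$.

Since eigenfunctions are harmonic, these are at most $2n+1$ conditions per cell. Their total number is at most $C_0n^3\kappa(\Omega)$, where $C_0$ is an absolute constant.

Suppose that the theorem is false. For every $n\ge 10$, there is then a domain $\Omega_n$ on which the eigenvalue $1$ has multiplicity greater than $C_0n^3\kappa(\Omega_n)$. Hence there is a nonzero eigenfunction $u_n$ that satisfies all the conditions.

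Choose a point $p_n$ at which $W_n|u_n|$ is at least half of its supremum, and normalize so that

$$
u_n(p_n)=1,\qquad |u_n|\le2\,W_n(p_n)/W_n . \tag{4.8}
$$

We show that this is impossible, passing to subsequences without further comment.

*Case 1: $p_n\in\mathcal E_n$.* We work in a cell whose core contains $p_n$. By (4.8) and Lemma 3.1, $|u_n|\le C$ in this cell. By (a), every limit of the $u_n$ vanishes to infinite order at $i/2$. Thus $u_n\to0$ locally uniformly in the open disc or half-disc.

For an interior cell, this contradicts $u_n(p_n)=1$. For a boundary chart with $\lambda_n$ bounded, the same contradiction follows from the equicontinuity in Lemma 4.2.

If $\lambda_n\to\infty$, then Lemma 4.3 and (b) give $\operatorname{Re}\alpha_n\to0$ and $\operatorname{Im}\alpha_n\to0$. Hence $u_n\to0$ uniformly on $[-\frac12,\frac12]$. By (4.3), the points $p_n$ stay away from the real axis, and we again have a contradiction.

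*Case 2: $p_n\notin\mathcal E_n$.* Then $p_n$ lies in a tube. We shift $t$ so that $p_n=(0,\varphi_n)$. The tube contains $\{|t|\le n\}$, and there is no marked value in this range.

The weight is bounded below by the term in (3.2) that attains the maximum at $p_n$. So (4.8) gives, for one choice of sign,

$$
|u_n(t,\varphi)|\le2\exp\Big(\pm\int_0^t\gamma_n\Big)\qquad\text{throughout the tube}. \tag{4.9}
$$

For interior tubes, $u_n$ converges to a nonzero harmonic function on the infinite cylinder that is bounded by $2e^{\pm t/2}$. A Fourier expansion in $\varphi$ shows that no such function exists.

For boundary tubes, we apply Lemma 4.4 and assume that $c_n(0)\to c\in[0,\infty]$.

We first show that $\beta=0$ if $0<c<\infty$. Otherwise, $c_n$ is strictly monotone on the entire tube for large $n$. It then takes the value $1$ at exactly one point, and this point tends to $-\beta^{-1}\log c$. The point is necessarily the marked one, which contradicts the absence of marked values in $[-n,n]$.

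It follows, for every $c\in[0,\infty]$, that $c_n\to c$ and $\gamma_n\to g(c)$ locally uniformly.

Suppose that $c<\infty$. Then $|\Phi_n'|\to c$ in $L^2_{\rm loc}$ on both sides. By Lemma 4.2 and (4.9), $u_n$ converges locally uniformly on the closed strip to a function $U$ that satisfies the assumptions of Lemma 4.5. Hence $U=0$, which contradicts $u_n(p_n)=1$.

Suppose finally that $c=\infty$. Fix one side of the strip, and let $M_n(t)$ be the supremum of $|u_n|$ over the segment $[t,t+\frac14]$ of that side. Lemma 4.3 applies on every fixed unit half-disc centred on the side. It gives

$$
M_n(t)-M_n(t+\tfrac14)\to0\qquad\text{for each }t.
$$

Thus $\limsup_nM_n(t+j/4)$ does not depend on $j\in\mathbb Z$. By (4.9), it is at most $Ce^{\pm(t+j/4)/2}$, so it must be zero.

Consequently, $u_n\to0$ locally uniformly on both sides. By (4.3), the points $p_n$ stay away from the sides, and $u_n$ converges to a nonzero function $U$ with zero boundary values and $|U|\le2e^{\pm t/2}$. This contradicts Lemma 4.5. ∎

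**Corollary 4.7.** *There is an absolute constant $C$ such that every Steklov eigenvalue of every bounded convex planar domain has multiplicity at most $C$. On a polygon with $N$ vertices, possibly with holes, every multiplicity is at most $CN$.*

*Proof.* In the first case $\kappa(\Omega)=2\pi$, and in the second $\kappa(\Omega)\le\pi N$. ∎

**Remark 4.8.** These bounds are uniform as a domain becomes arbitrarily thin, as its angles degenerate, or as its holes shrink or approach each other.

## 5. Optimality of the bound

We now construct domains whose multiplicities are proportional to their total curvature. Each hole carries a localized mode of high angular order. Small changes of shape give this mode adjustable multipole moments of lower order, which we use to cancel the interactions between the holes. Throughout this section, functions and densities are even under $z\mapsto\bar z$.

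**Lemma 5.1.** *Let $n\ge2$. For $(\tau,\ell)\in\mathbb R^{n-1}\times\mathbb R$ near zero, there is a smooth family of smooth convex domains $D(\tau,\ell)$, symmetric about the real axis, with $D(0,0)=B_n$ and the following property. Outside $D(\tau,\ell)$ there is a harmonic function $v$, depending smoothly on $(\tau,\ell)$, such that*

$$
\partial_\nu v=(1+\ell)v\ \text{ on }\partial D,\qquad v=\operatorname{Re}\sum_{k=1}^{n}\tau_kz^{-k}+O(|z|^{-n-1}),\qquad \tau_n=1 .
$$

*Here $\nu$ points into $D$.*

*Proof.* For small $p\in\mathbb R^n$, let $\Psi_p(z)=z+O(1/z)$ be defined by

$$
\Psi_p'=1+\sum_{k=0}^{n-1}p_kz^{-n-k}.
$$

It maps $\{|z|>1\}$ conformally onto the exterior of a symmetric smooth convex domain. The Steklov problem for bounded functions on this exterior becomes $\Lambda_0w=e\,|\Psi_p'|\,w$ on the unit circle, where $\Lambda_0\cos k\varphi=k\cos k\varphi$.

At $p=0$, the eigenvalue $e=n$ is simple among even functions. Hence it depends smoothly on $p$, as does the eigenfunction $w=\sum_kw_k\cos k\varphi$ normalized by $w_n=1$. Since

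$$
|\Psi_p'|=1+\sum_{k=0}^{n-1} p_k\cos(n+k)\varphi+O(|p|^2),
$$

linearization gives

$$
(k-n)w_k=\tfrac n2p_k+O(|p|^2),\qquad 0\le k<n .
$$

We can therefore prescribe small values of $w_0,\dots,w_{n-1}$, and we take $w_0=0$. As $\Psi_p(z)=z(1+O(z^{-n}))$, the numbers $w_1,\dots,w_n$ are also the first coefficients in the physical coordinate.

Finally, we dilate by $e/(1+\ell)$ and renormalize. This makes the eigenvalue equal to $1+\ell$, and changes the parameters by a local diffeomorphism fixing zero. ∎

**Theorem 5.2.** *For every $N\ge1$, one can remove $N$ smooth convex holes from the unit disc so that the resulting domain has a Steklov eigenvalue of multiplicity at least $N$.*

*Proof.* Let $\sigma\in\mathbb N+\frac12$ be large and put $\rho=1/\sigma$. Fix distinct points $a_1,\dots,a_N\in(-1,1)$. The holes are $a_j+\rho D_j$, where $D_j$ comes from Lemma 5.1 with an order $n_j$ that is chosen in Step 3.

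*Step 1: an integral formulation.* The Green function of the unit disc with the boundary condition $\partial_\nu u=\sigma u$ is $G_\sigma=-\frac1{2\pi}\log|z-\zeta|+H_\sigma$, where

$$
2\pi H_\sigma(z,\zeta)=-\frac1\sigma+\operatorname{Re}\sum_{k\ge1}\frac1k\,\frac{k+\sigma}{k-\sigma}\,(z\bar\zeta)^k .
$$

We have $|k+\sigma|/|k-\sigma|\le4k+1$. Hence, as $\sigma\to\infty$, the function $H_\sigma$ converges locally uniformly, with all derivatives, to $H=\frac1{2\pi}\log|1-z\bar\zeta|$. We write $G=-\frac1{2\pi}\log|z-\zeta|+H$.

For densities $\psi_j\in H^{-1/2}(\partial D_j)$, set

$$
u(z)=\sum_j\int_{\partial D_j}G_\sigma(z,a_j+\rho\zeta)\,\psi_j(\zeta)\,|d\zeta| .
$$

Let $\Lambda_j$ be the interior Dirichlet-to-Neumann map of $D_j$. By the jump relation, $u$ solves (1.1) on the perforated disc exactly when

$$
\psi_j=(1+\Lambda_j)\,u(a_j+\rho\,\cdot)\qquad\text{for all }j.
$$

In that case $u$ determines $\psi$. Let $S_j$ be the single layer operator on $\partial D_j$ with kernel $-\frac1{2\pi}\log|z-\zeta|$, and put $R_j=(1+\Lambda_j)^{-1}$. The condition above says that $\psi$ lies in the null space of the symmetric form

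$$
\begin{aligned}
Q(\psi,\psi')={}&\sum_j\Big(\big\langle(S_j-R_j)\psi_j,\psi_j'\big\rangle+\frac{\log\sigma}{2\pi}\int\psi_j\int\psi_j'\Big)\\
&+\sum_{i,j}\iint K_{ij}(a_i+\rho z,a_j+\rho\zeta)\,\psi_i(z)\,\psi_j'(\zeta),
\end{aligned}
$$

where $K_{ij}=G_\sigma$ for $i\ne j$ and $K_{jj}=H_\sigma$.

*Step 2: reduction to a matrix.* Let $v_j$ be the function from Lemma 5.1, and put $\psi_j^*=(1+\ell_j+\Lambda_j)v_j$. Then $v_j$ is the single layer potential of $\psi_j^*$. Therefore

$$
(S_j-R_j)\psi_j^*=-\ell_jR_jv_j,\qquad\int\psi_j^*=0,\qquad\int\zeta^k\psi_j^*=2\pi k\,\tau_{jk}\quad(1\le k\le n_j). \tag{5.1}
$$

We take

$$
\tau_{jk}=\rho^{\,n_j-k}t_{jk},\qquad \ell_j=\rho^{\,2n_j}q_j,\qquad \phi_j=\rho^{-n_j}\psi_j^*,
$$

where $t_{jn_j}=1$ and the other parameters $(t,q)$ range over a bounded set. If $h$ is harmonic near $a_j$, then a Taylor expansion and (5.1) give

$$
\int h(a_j+\rho\zeta)\,\phi_j(\zeta)\,|d\zeta|=T_jh+O(\rho),\qquad T_jh=\sum_{k=1}^{n_j}\frac{2\pi t_{jk}}{(k-1)!}\,\partial_x^kh(a_j). \tag{5.2}
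$$

We identify densities on $\partial D_j$ with densities on $\partial B_{n_j}$ through the smooth parametrization, preserving their integrals. As $\sigma\to\infty$, the curve $\partial D_j$ tends smoothly to this circle, and $\psi_j^*$ tends to a nonzero multiple of $\cos n_j\varphi$. Each density can thus be written uniquely as

$$
\psi_j=\xi_j\phi_j+\eta_j(\log\sigma)^{-1/2}+\chi_j,
$$

where $\xi_j,\eta_j\in\mathbb R$ and $\chi_j$ lies in the closed span of $\cos k\varphi$, $k\ge1$, $k\ne n_j$.

In these coordinates, $Q$ converges in norm to a block diagonal form, uniformly in $(t,q)$. Indeed, by (5.1), (5.2) and $\int\chi_j=0$, the terms coupling $\xi$ and $\chi$ are $O(\rho)$. The terms coupling $\eta$ to $\xi$ or $\chi$ are $O((\log\sigma)^{-1/2})$.

The limiting $\eta$-block is diagonal and positive. The limiting $\chi$-block acts on the $j$th circle by the multipliers

$$
\frac{n_j}{2k}-\frac{n_j}{n_j+k},\qquad k\ne n_j .
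$$

These are nonzero and of order $1/k$, so this block is also invertible. The limiting $\xi$-block is the symmetric matrix $M(t,q)$ with entries

$$
M_{ij}=(T_i\otimes T_j)G\quad(i\ne j),\qquad M_{jj}=(T_j\otimes T_j)H-c_jq_j,
$$

where $c_j=\int_{\partial B_{n_j}}(\operatorname{Re}z^{-n_j})^2>0$.

For large $\sigma$, we eliminate $\eta$ and $\chi$. The Schur complement $M^\sigma(t,q)$ is a symmetric $N\times N$ matrix that is continuous in $(t,q)$ and converges to $M$ uniformly on bounded sets. If $M^\sigma(t,q)=0$, then $\sigma$ has multiplicity at least $N$.

*Step 3: a regular zero of $M$.* We choose $n_j$, $t_j$ and $q_j$ by induction on $j$. For $i<j$, let $h_i$ be the result of applying $T_i$ to the first variable of $G$. This function is even, is harmonic away from $a_i$, and has a pole at $a_i$. Hence no nontrivial combination of the $h_i$ is constant near $a_j$.

An even harmonic function is determined near $a_j$ by its $x$-derivatives at $a_j$. So if $n_j$ is large enough, the vectors

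$$
\big(\partial_x^kh_i(a_j)\big)_{k=1}^{n_j-1},\qquad i<j,
$$

are linearly independent. The affine map $t_j\mapsto(M_{ij})_{i<j}=(T_jh_i)_{i<j}$ is then onto. We choose $t_j$ so that it vanishes, and then $q_j$ so that $M_{jj}=0$.

At the resulting parameters, $M=0$. The entries $(M_{ij})_{i\le j}$ depend only on $(t_i,q_i)_{i\le j}$, and their derivative with respect to $(t_j,q_j)$ is onto. By this triangular structure, the derivative of $M$ maps onto the space of symmetric matrices.

We restrict to a small ball in an affine subspace on which this derivative is bijective. Then $M$ has degree $\pm1$ at zero. By uniform convergence, the same holds for $M^\sigma$ when $\sigma$ is large, and so $M^\sigma$ has a zero. ∎

The domains in Theorem 5.2 have total curvature $2\pi(N+1)$, and the disc has double eigenvalues. Combining this with Theorem 4.6, we obtain the order of the maximal multiplicity.

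**Corollary 5.3.** *For $\kappa\ge2\pi$, let $\mathcal M(\kappa)$ be the largest multiplicity of a Steklov eigenvalue among the domains that satisfy Assumption 2.1 and $\kappa(\Omega)\le\kappa$. Then*

$$
\max\big\{2,\ \lfloor\kappa/2\pi\rfloor-1\big\}\le\mathcal M(\kappa)\le C\kappa .
$$

## 6. Generalizations and future work

We close with three questions that our results do not answer.

### 6.1. Explicit constants

The constant in Theorem 4.6 comes from a compactness argument and is not explicit. It would be of particular interest to find the largest multiplicity that occurs on a convex domain.

### 6.2. Simply connected domains

The upper bound holds for every connectivity, while the examples in Section 5 use many holes. They therefore do not determine how the maximal multiplicity depends on $\kappa$ among simply connected domains.

### 6.3. Riemannian surfaces

The decomposition in Section 3 applies to any orientable surface with boundary. The planar embedding enters through the functions $\Phi$ and Koebe's estimate, which makes the local constants independent of $\kappa(\Omega)$. An extension to Riemannian surfaces, with the total absolute Gaussian curvature added to $\kappa$, would need a substitute for this estimate.

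## References

[1] G. Alessandrini and R. Magnanini, *Elliptic equations in divergence form, geometric critical points of solutions, and Stekloff eigenfunctions*, SIAM J. Math. Anal., 25 (1994), pp. 1259–1268.

[2] S. Audet-Beaumont, *Constructing surfaces with first Steklov eigenvalue of arbitrarily large multiplicity*, arXiv:2412.07692, 2024.

[3] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, Boston, 1992.

[4] Z. Chen, C.-G. Long, and S. Zhang, *Sharp universal bound on the multiplicity of Dirichlet, Neumann, and Robin eigenvalues on bounded plane domains*, arXiv:2611.39408, 2026.

[5] Y. Colin de Verdière, *Sur une hypothèse de transversalité d'Arnold*, Comment. Math. Helv., 63 (1988), pp. 184–193.

[6] B. Colbois, A. Girouard, C. Gordon, and D. Sher, *Some recent developments on the Steklov eigenvalue problem*, arXiv:2212.12528.

[7] A. Fraser and R. Schoen, *Sharp eigenvalue bounds and minimal surfaces in the ball*, Invent. Math., 203 (2016), pp. 823–890.

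[8] A. Girouard, L. Parnovski, I. Polterovich, and D. A. Sher, *The Steklov spectrum of surfaces: asymptotics and invariants*, Math. Proc. Cambridge Philos. Soc., 157 (2014), pp. 379–389.

[9] A. Girouard and I. Polterovich, *Spectral geometry of the Steklov problem*, J. Spectr. Theory, 7 (2017), pp. 321–359. For later developments, see [6].

[10] P. Jammes, *Multiplicité du spectre de Steklov sur les surfaces et nombre chromatique*, Pacific J. Math., 282 (2016), pp. 145–171.

[11] M. Karpukhin, G. Kokarev, and I. Polterovich, *Multiplicity bounds for Steklov eigenvalues on Riemannian surfaces*, Ann. Inst. Fourier, 64 (2014), pp. 2481–2502.

[12] M. Levitin, L. Parnovski, I. Polterovich, and D. A. Sher, *Sloshing, Steklov and corners: asymptotics of Steklov eigenvalues for curvilinear polygons*, Proc. Lond. Math. Soc., 125 (2022), pp. 359–487.

[13] H. Lewy, *Water waves on sloping beaches*, Bull. Amer. Math. Soc., 52 (1946), pp. 737–775.

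[14] R. Nittka, *Regularity of solutions of linear second order elliptic and parabolic boundary value problems on Lipschitz domains*, J. Differential Equations, 251 (2011), pp. 860–880.

[15] F. Pacard and T. Rivière, *Linear and Nonlinear Aspects of Vortices*, Birkhäuser, Boston, 2000.

[16] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, Berlin, 1992.

[17] L. Simon, *Isolated singularities of extrema of geometric variational problems*, in Harmonic Mappings and Minimal Immersions, Lecture Notes in Math. 1161, Springer, Berlin, 1985, pp. 206–277.
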